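\documentclass{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
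\newcommand{\NN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cp}{{\cup}}
\newcommand{\ca}{{\cap}}
\newcommand{\slt}{\mathfrak{sl}_2}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Br}{Br}

\begin{document}
\title{A derived McKay correspondence for all smooth projective moduli spaces in a K3 category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cA$ be any connected $2$-Calabi--Yau dg category and let $M$ be a smooth projective moduli space of objects of $\cA$, of dimension $2n\geq 4$ and with $H^1(M,\OO_M)=0$. We prove that $\Sym^n(\cA)$ is equivalent to the derived category of $M$, twisted by a power of the Brauer class of the universal family. This is the equivalence conjectured by Zhang. It applies to every twisted K3 surface, every smooth cubic fourfold and every smooth Gushel--Mukai fourfold, in every dimension.
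\end{abstract}

\section{Introduction}
Nordström \cite{N}, and independently Anno, Baranovsky and Logvinenko \cite{ABL}, proved that for a small dg category $\cA$ there is an isomorphism
\begin{align}\label{fock}
\bigoplus_{n\geq 0}HH_\bullet(\Sym^n(\cA))t^n\cong \Sym^\bullet\Big(\bigoplus_{i\geq 1}HH_\bullet(\cA)t^i\Big),
\end{align}
as conjectured in \cite{BFK}. If $\cA=D^b(S)$ for a surface $S$, this is a form of Göttsche's formula, because $\Sym^n(\cA)$ is then the derived category of the Hilbert scheme $S^{[n]}$ \cite{BKR,Hai}. A noncommutative K3 surface, such as the Kuznetsov component of a cubic fourfold, has no Hilbert scheme. It does have hyperkähler moduli spaces, and it has been expected that these are the geometry behind (\ref{fock}). For a cubic fourfold, Galkin conjectured that $\Sym^2(\cA)$ is the derived category of the Fano variety of lines, and Popov \cite{Po} made a similar prediction for $\Sym^4(\cA)$ and the Lehn--Lehn--Sorger--van Straten eightfold. The general conjecture, which involves a Brauer class, is due to Zhang \cite{Zh}; see the introduction of \cite{HS} for the formulation used here. We prove the following (theorem \ref{main}; the terms are explained in definitions \ref{cy} and \ref{moduli}).

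\begin{theorem*}
Let $\cA$ be a connected $2$-Calabi--Yau category. Let $M$ be a smooth projective moduli space of objects of $\cA$ with an $\alpha$-twisted universal family. Assume that $\dim M=2n\geq 4$ and $H^1(M,\OO_M)=0$. Then there is an equivalence of dg categories
$$D^b(M,\alpha^{-n})\simeq \Sym^n(\cA).$$
\end{theorem*}

There is no genericity assumption on $\cA$. Nor do we assume that $\cA$ is of geometric origin or that it deforms to a K3 surface. The proof uses no Hodge theory, no hyperholomorphic bundles and no deformation argument. It does not use \cite{BKR,Hai} either, so for a K3 surface it gives an equivalence $D^b(S^{[n]})\simeq \Sym^n(D^b(S))$ that is independent of the $n!$ theorem. Zhang's conjecture also predicts that every variety of $K3^{[n]}$-type is a moduli space in some K3 category; we do not address that part.

We argue in three steps. First, the external powers of the universal family $\UU$ give functors
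$$\Sym^{n-2}(\cA)^{op}\xrightarrow{\ E'\ }D^b(M,\alpha^{-n})\xrightarrow{\ E\ }\Sym^n(\cA),$$
and we show that these look like the weight spaces $-3,-1,1$ of a categorical $\slt$-action (proposition \ref{geometrictriple}). In a genuine action, the Rickard complex of Chuang and Rouquier \cite{CR} would identify the weights $-1$ and $1$. But that complex involves all the negative weights, and with only three weights we cannot even state the braid relation. The second step shows that the missing relations hold automatically up to nilpotent errors (proposition \ref{key}). The third step lifts the Rickard complex through these errors and forms its convolution (theorem \ref{abstract}). The last two steps are purely categorical.

Several cases of the theorem were known. Kemboi and Segal \cite{KS} proved Galkin's conjecture, after partial results of Bottini and Huybrechts \cite{BH}. Zhang \cite{Zh} treated moduli spaces on K3 surfaces under numerical conditions, which include all fine moduli spaces. Hartlieb and Shah \cite{HS} treated certain moduli spaces of Picard rank two with a rational Lagrangian fibration. For $n\geq 3$ these results concern derived categories of twisted K3 surfaces. The closest work is that of Li Bassi \cite{LB}, who proves the case $n=2$ for ordinary Gushel--Mukai fourfolds by correcting the functor with kernel $\UU^{\boxtimes 2}$ by one cone. The isomorphism (T2) below is, for $n=2$, lemma 3.2 of that paper. Li Bassi also shows that the untwisted statement can fail for odd $n$, and leaves a case with $n=6$ open; corollary \ref{examples} settles it.

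Krug \cite{Kr} used the kernels $\UU^{\boxtimes n}$ to embed derived categories of moduli spaces into symmetric powers when there is no $\Ext^2$. Convolutions of Rickard complexes were introduced by Cautis, Kamnitzer and Licata \cite{CKL}, and Addington and Takahashi \cite{AT} applied them to an $\slt$-action on moduli spaces of sheaves on a K3 surface. The principle that some relations of a categorical action force the others appears in \cite{CL,Bru}, where all the weight spaces are given.

\subsection{Plan of the paper}
Section \ref{warmup} shows where $\slt$ comes from by a computation on points.

Section \ref{background} collects what we need about Calabi--Yau categories, their moduli spaces and the $2$-category of $\slt$.

Section \ref{triples} proves that three consecutive weights suffice to produce an equivalence.

Section \ref{mainsection} constructs these three weights from a moduli space and deduces the theorem and its corollaries.

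\subsection{Conventions}
The ground field $k$ is algebraically closed of characteristic zero. Dg categories are taken up to Morita equivalence, so we assume that they are pretriangulated and idempotent complete. This applies in particular to tensor products and to $\Sym^n(\cA)=(\cA^{\otimes n})^{S_n}$. All functors are derived. For a complex $H$ we write $\Sym^mH=(H^{\otimes m})^{S_m}$, with the Koszul sign rule, and we identify this with the corresponding part of the free graded commutative algebra on $H$.

Our $2$-categories are $k$-linear, additive and graded, and we treat them as strict. The $2$-morphisms in our diagrammatic calculations have even degree, so the interchange law holds without signs.

\subsection{Warm up computation}\label{warmup}
Write $U_p$ for the object corresponding to $p\in M$. The functor $E$ sends $\OO_p$ to $U_p^{\boxtimes n}$, and
$$\Ext^\bullet(U_q^{\boxtimes m},U_p^{\boxtimes m})=\Sym^m\Ext^\bullet(U_q,U_p).$$
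If $p\neq q$ then $\Ext^\bullet(U_q,U_p)=W[-1]$ and $\Ext^\bullet(U_p,U_q)=W^\vee[-1]$ with $\dim W=2n-2$, and we have $\Lambda^nW\cong\Lambda^{n-2}W^\vee$. If $p=q$ then $\Ext^\bullet(U_p,U_p)=k\oplus V[-1]\oplus k[-2]$ with $V=T_pM$. For $i\leq m$, the degree $i$ part of its $m$-th symmetric power is $\Lambda^iV\oplus\Lambda^{i-2}V\oplus\cdots$, and the degrees $i$ and $2m-i$ have the same dimension. In both cases we get an isomorphism of graded vector spaces
$$\Ext^\bullet(U_q^{\boxtimes n},U_p^{\boxtimes n})\cong \Ext^\bullet(U_p^{\boxtimes (n-2)},U_q^{\boxtimes (n-2)})[-2]\oplus\Ext^\bullet(\OO_q,\OO_p).$$
This has the shape of the relation $fe=ef+1$, which holds on the weight space $-1$ of a representation of $\slt$. Proposition \ref{geometrictriple} turns it into an isomorphism of functors.

\section{Dg categories and categorified $\slt$}\label{background}
The material in this section is standard or follows quickly from the literature.

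\subsection{Smooth and proper dg categories}
Let $\fK$ be the $2$-category of smooth and proper dg categories, in which $\fK(\cX,\cY)$ is the homotopy category of $\cX^{op}\otimes\cY$, that is, of perfect bimodules \cite{To}. The total space $\Hom^\bullet$ between two $1$-morphisms is finite dimensional. Every $1$-morphism has both adjoints, and they differ by the Serre functors.

Let $M$ be a smooth projective variety and $\alpha\in\Br(M)$. Then $D^b(M,\alpha)$ is smooth and proper, with opposite $D^b(M,\alpha^{-1})$. The $1$-morphisms to and from it are twisted families over $M$, and they are composed by convolution. Suppose that $\dim M=2n$ and $\omega_M\cong\OO_M$. For $\GG\in D^b(M,\alpha)\otimes\cX$, the functor $\Phi=R\Gamma(M,-\otimes\GG):D^b(M,\alpha^{-1})\to\cX$ has right adjoint $\Phi^R=\cHom(\GG,-)[2n]$, by Grothendieck duality. So $\Phi^R\Phi$ has kernel $\cHom(\GG_2,\GG_1)[2n]$. Here subscripts denote pullback from the factors of $M\times M$, and the first factor is the input. If $\alpha=1$, the same duality gives
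\begin{align}\label{duality}
\End^\bullet(R\Gamma(M,\GG))\cong H^\bullet\big(M\times M,\cHom(\GG_2,\GG_1)[2n]\big).
\end{align}

\subsection{Calabi--Yau categories}
\begin{deff}\label{cy}
A smooth and proper dg category is \emph{$d$-Calabi--Yau} if its Serre functor is isomorphic to $[d]$ in $\fK$. It is \emph{connected} if $HH^0=k$ and $HH^i=0$ for $i<0$.
\end{deff}

The derived category of a twisted K3 surface is connected $2$-Calabi--Yau, and so is the Kuznetsov component of a smooth cubic or Gushel--Mukai fourfold; see \cite{Pe}.

\begin{lemma}\label{cylemma}
Let $\cA$ be connected $2$-Calabi--Yau.

(i) The category $\Sym^n(\cA)$ is connected $2n$-Calabi--Yau.

(ii) If $U\in\cA$ has $\chi(U,U)\neq0$, then some $h\in HH^2(\cA)$ has nonzero image in $\Ext^2(U,U)$.
\end{lemma}
\begin{proof}
If $\cX$ is $d$-Calabi--Yau then $R\Hom_{\cX^e}(\cX,\cX)\cong(\cX\otimes_{\cX^e}\cX)^\vee[-d]$, so $HH^i(\cX)\cong HH_{i-d}(\cX)^\vee$. In particular $HH_{-2}(\cA)=k$ and $HH_i(\cA)=0$ for $i<-2$.

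The category $\Sym^n(\cA)$ is Morita equivalent to $\cA^{\otimes n}\rtimes S_n$, so it is smooth and proper. Its Serre functor is $[2n]$ because $S_n$ acts trivially on $k[2]^{\otimes n}$. By (\ref{fock}) its Hochschild homology is $k$ in degree $-2n$ and vanishes in lower degrees. This proves (i).

The map $HH^2(\cA)\to\Ext^2(U,U)$ is dual to the map $\Hom(U,U)\to HH_0(\cA)$, which sends the identity to the Chern character of $U$. This class is nonzero because the Euler form factors through the Chern character \cite{Sh}. This proves (ii).
\end{proof}

For $h\in HH^2(\cA)$ we write $h^{(m)}\in HH^2(\Sym^m(\cA))$ for the sum of the actions of $h$ on the $m$ factors.

\subsection{Moduli spaces}
\begin{deff}\label{moduli}
A \emph{smooth projective moduli space of objects} of $\cA$ is a connected smooth projective variety $M$, together with $\alpha\in\Br(M)$ and a family $\UU\in D^b(M,\alpha)\otimes\cA$, such that for all closed points $p,q$:

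(i) $\Ext^{\leq0}(U_p,U_q)$ is zero if $p\neq q$, and is $k\cdot\mathrm{id}$ if $p=q$;

(ii) the Kodaira--Spencer map $T_pM\to\Ext^1(U_p,U_p)$ is an isomorphism.
\end{deff}

Fix such a space of dimension $2n\geq4$, with $\cA$ connected $2$-Calabi--Yau. Let $\Delta\subset M\times M$ be the diagonal and put
$$H:=\cHom(\UU_2,\UU_1).$$
This is a perfect complex twisted by $\alpha\boxtimes\alpha^{-1}$. By Serre duality, $H^\vee$ is the pullback of $H[2]$ under the exchange of the factors. For K3 surfaces the structure of $H$ is familiar, see \cite{MM}.

\begin{lemma}\label{local}
(i) Away from $\Delta$ we have $H\cong W[-1]$, with $W$ locally free of rank $2n-2$.

(ii) Let $(R,\mathfrak m)$ be the completed local ring of $M\times M$ at a closed point of $\Delta$, and let $I$ be the ideal of $\Delta$. Over $R$ the complex $H$ is represented by
$$Re\xrightarrow{\ a\ }V\xrightarrow{\ b\ }Rf$$
in degrees $0,1,2$, where $V$ is free of rank $2n$. The entries of $a$ generate $I$, and so do those of $b$. There is a nondegenerate $\xi\in\Lambda^2V$ such that $c:=ef+\xi$ is a cocycle in $\Sym^2H$.

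(iii) The cohomology sheaves of $H|_\Delta$ are $\OO_M,T_M,\OO_M$, and $\omega_M\cong\OO_M$.

(iv) If $H^1(M,\OO_M)=0$, then $\NN:=(\det H)^{-1}$ is isomorphic to $\LL^{-1}\boxtimes\LL$ for an $\alpha^{2-2n}$-twisted line bundle $\LL$.
\end{lemma}
\begin{proof}
By Serre duality, the fibres of $H$ on $\Delta$ have cohomology of dimensions $1,2n,1$ in degrees $0,1,2$, and the other fibres are concentrated in degree $1$. The Euler characteristic is constant. This gives (i) and the shape of the minimal complex in (ii).

The identity of $\UU$ is a cocycle of $H|_\Delta$ which is nonzero in every fibre, so the entries of $a$ lie in $I$. The derivative of $a$ along the first factor is the Kodaira--Spencer map, up to sign. So the entries form a basis of $I/\mathfrak mI$, and hence a regular sequence generating $I$. By duality the same holds for $b$. The relations among the members of a regular sequence are the Koszul relations. Therefore $ba=0$ implies $b=\omega(a(e),-)$ for some $\omega\in\Lambda^2V^\vee$. Comparing the two bases of $I/\mathfrak mI$ shows that $\omega$ is nondegenerate. We take $\xi=\pm\omega^{-1}$, with the sign for which $d\xi=-a(e)f$.

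The differentials of the minimal complex vanish on $\Delta$, so the cohomology sheaves of $H|_\Delta$ are locally free. They are identified by the identity section, the Kodaira--Spencer map and duality. The Yoneda product is a nondegenerate alternating form on $T_M$, whose Pfaffian trivializes $\omega_M$.

For (iv), let $\LL$ be the restriction of $\NN$ to some $\{p\}\times M$. Then $\NN\otimes(\LL\boxtimes\LL^{-1})$ is an untwisted line bundle which is trivial on $\{p\}\times M$. As $H^1(M,\OO_M)=0$, it is pulled back from the first factor. It is trivial on $\Delta$ by (iii), hence trivial.
\end{proof}

\subsection{The $2$-category of $\slt$}\label{sl2}
Let $\fU$ be the idempotent complete graded $2$-category of Lauda and Rouquier \cite{La,Ro}; the two definitions agree by \cite{Bru}. Its objects are the integers, called weights. Its $1$-morphisms are generated by $\sE:\lambda\to\lambda+2$ and $\sF:\lambda\to\lambda-2$. We use the following facts.

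\medskip
(U1) The two adjoints of $\sE1_\lambda$ are the shifts of $\sF$ by $\pm(\lambda+1)$. There are a dot $x\in\End^2(\sE)$ and a crossing $\tau\in\End^{-2}(\sE\sE)$ satisfying the nil Hecke relations. The mate $\sigma:\sE\sF\to\sF\sE$ of $\tau$, together with dotted units or counits, identifies one of $\sE\sF1_\lambda$ and $\sF\sE1_\lambda$ with the sum of the other and $|\lambda|$ shifts of $1_\lambda$. For $\lambda=-1$, this says that $\sigma$ and the unit give $\sE\sF1_{-1}\oplus1_{-1}\cong\sF\sE1_{-1}$. We have $\End^0(1_\lambda)=\End^0(\sE1_\lambda)=k$ and $\End^{<0}(\sF\sE1_{-1})=0$. The algebra $\End^\bullet(1_{\pm1})$ is nonnegatively graded, and it is generated by the dotted circles whose interior has weight $\mp1$. See \cite[\S\S8--9]{La}.

\medskip
(U2) Modulo $2$-morphisms that factor through sums of shifts of shorter monomials in $\sE$ and $\sF$, the algebra $\End^\bullet(\sE^a\sF^b1_\lambda)$ is a quotient of $NH_a\otimes NH_b\otimes\End^\bullet(1_\lambda)$, where $NH_a$ is the nil Hecke algebra \cite[\S3.2]{KL}.

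\medskip
(U3) For $N\geq0$, the $2$-category $\fU$ acts by exact functors on the categories of finite dimensional graded modules over the rings $H^\bullet(\Gr(j,2N+1))$, placed in weight $2j-2N-1$ \cite[\S7]{La}. Applying $\sE$ to the simple module in weight $-1$, or $\sF$ to the simple module in weight $1$, gives a shift of $H^\bullet(\mathbb P^N)$. The dot acts on it as the hyperplane class, up to sign.

\medskip
(U4) For $\lambda<0$ there is the \emph{Rickard complex} of $1$-morphisms $\lambda\to-\lambda$
$$\Theta_\lambda=\big[\cdots\to\sE^{(-\lambda+2)}\sF^{(2)}\to\sE^{(-\lambda+1)}\sF\to\sE^{(-\lambda)}\big],$$
in homological degrees $\dots,2,1,0$. We have suppressed the grading shifts. The terms are indecomposable and the differentials are nonzero. This complex is invertible up to homotopy. For $\lambda\leq-3$, the complex $\Theta_{\lambda+2}\sE$ is homotopy equivalent to a grading shift of $\sF\Theta_\lambda$, moved up by one homological degree. See \cite[Theorem 6.4]{CR}, \cite[\S4]{Cau} and \cite[Theorem 1.3]{Ve}; some references state this for the adjoint complex.

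\section{An equivalence from three weights}\label{triples}
\subsection{Triples}
\begin{deff}\label{triple}
A \emph{triple} in a $2$-category consists of $1$-morphisms $\cB\xrightarrow{E'}\cC\xrightarrow{E}\cD$ with right adjoints $F',F$, and of $2$-morphisms $x\in\End^2(E)$, $x'\in\End^2(E')$ and $\tau\in\End^{-2}(EE')$. We write $\eta,\eta'$ for the units and $\epsilon,\epsilon'$ for the counits. We require the following.

(T1) In $\End^\bullet(EE')$ we have $\tau^2=0$ and $x\tau-\tau x'=1=\tau x-x'\tau$.

(T2) If $\sigma:=(FE\epsilon')(F\tau F')(\eta E'F')$, then $(\sigma,\eta):E'F'[2]\oplus1_\cC\to FE$ is an isomorphism.

(T3) $F$ is also left adjoint to $E$. Moreover $\End^0(E)=k$, $\End^0(1_\cD)=k$ and $\End^{-2}(FE)=0$.
\end{deff}

By (U1), the weights $-3,-1,1$ form a triple in $\fU$, after changing the sign of $\tau$ if necessary.

We first eliminate $\cB$. A \emph{word} is an alternating composite of $E$ and $F$, possibly empty. We number its letters from the right. Let $y\in\End^2(F)$ be the mate of $x$ under $(\eta,\epsilon)$, and let $x_i$ denote $x$ or $y$ acting on the $i$-th letter. We call the $x_i$ \emph{dots}. Given a second adjunction $\bar\eta:1\to EF$, $\bar\epsilon:FE\to1$, let $\cp_i$ be the unit that creates the letters $i,i+1$, and let $\ca_i$ be the counit that removes them. Thus $\ca_{i\pm1}\cp_i=1$.

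\begin{lemma}\label{relations}
A triple determines a second adjunction, and an endomorphism $\psi$ of degree $-2$ of each of $EFE$ and $FEF$, with the following properties. Let $\psi_i$ denote $\psi$ acting on the letters $i,i+1,i+2$. Then on all words
\begin{gather}
x_i\cp_i=x_{i+1}\cp_i,\qquad\ca_ix_i=\ca_ix_{i+1},\qquad\ca_i\cp_i=1,\qquad\ca_i\psi_{i+1}\cp_i=0,\label{r0}\\
x_{i+2}\psi_i-\psi_ix_i=1-\cp_{i+1}\ca_i,\label{ra}\\
x_i\psi_i-\psi_ix_{i+2}=\cp_i\ca_{i+1}-1,\label{rb}\\
x_{i+1}\psi_i-\psi_ix_{i+1}=\cp_i\ca_{i+1}-\cp_{i+1}\ca_i.\label{rc}
\end{gather}
\end{lemma}
\begin{proof}
Let $(\rho,\bar\epsilon)$ be the inverse of $(\sigma,\eta)$, so that
$$\rho\sigma=1,\quad\rho\eta=0,\quad\bar\epsilon\sigma=0,\quad\bar\epsilon\eta=1,\quad\sigma\rho+\eta\bar\epsilon=1.$$
By (T3) we have $\Hom^0(FE,1)\cong\End^0(E)=k$. So $\bar\epsilon$ is the counit of an adjunction; call its unit $\bar\eta$. Let $y'$ be the mate of $x'$. Substituting (T1) into the definition of $\sigma$ gives
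$$x\sigma=\sigma x'+\eta\epsilon',\qquad y\sigma=\sigma y'+\eta\epsilon'.$$
Put $\nu:=\rho x\eta=\rho y\eta$. Composing on the right with $\sigma\rho+\eta\bar\epsilon=1$ we find
$$\rho x=x'\rho+\nu\bar\epsilon,\qquad\rho y=y'\rho+\nu\bar\epsilon,\qquad\bar\epsilon x=\epsilon'\rho+(\bar\epsilon x\eta)\bar\epsilon=\bar\epsilon y.$$
So $y$ is the mate of $x$ under both adjunctions. This gives the first two relations in (\ref{r0}).

From now on we abbreviate $\tau F'$ to $\tau$. We claim that
\begin{align}\label{twomates}
(E\epsilon')\tau(E\rho)=\epsilon E-E\bar\epsilon,\qquad(E\sigma)\tau(E\nu)=\bar\eta E-E\eta.
\end{align}
The definition of $\sigma$ gives $(\epsilon E)(E\sigma)=(E\epsilon')\tau$, and composing with $E\rho$ yields the first formula. For the second, consider
$$\delta:=\tau(E\nu)-(E\rho)(\bar\eta E)\in\Hom^2(E,EE'F').$$
Each of the two composites $g=\tau(E\nu)$ and $g=(E\rho)(\bar\eta E)$ satisfies $x'g=gx-E\nu$. Hence $x'\delta=\delta x$. The element $\tau\delta$ lies in $\Hom^0(E,EE'F')\cong\Hom^0(FE,E'F')$, and $\sigma$ embeds this space in $\End^{-2}(FE)=0$. Therefore
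$$\delta=(x\tau-\tau x')\delta=x\tau\delta-\tau\delta x=0.$$
Applying $E\sigma$ gives the second formula. It follows that $(\epsilon\bar\eta-1)E=(E\epsilon')\tau^2(E\nu)=0$. Since $\End^0(1_\cD)=k$ we get $\epsilon\bar\eta=1$, which completes the proof of $\ca_i\cp_i=1$.

On $EFE$ define $\psi:=(E\sigma)\tau(E\rho)$. The formulas above give
\begin{align*}
x_3\psi&=\psi x_1-(E\sigma)\tau(E\nu)(E\bar\epsilon)+E(\sigma\rho),\\
x_1\psi&=\psi x_3-E(\sigma\rho)+(E\eta)(E\epsilon')\tau(E\rho),\\
x_2\psi&=\psi x_2-(E\sigma)\tau(E\nu)(E\bar\epsilon)+(E\eta)(E\epsilon')\tau(E\rho).
\end{align*}
By (\ref{twomates}) and $\sigma\rho=1-\eta\bar\epsilon$, these are (\ref{ra}), (\ref{rb}) and (\ref{rc}). On $FEF$ define $\psi:=-\ca_4\psi_2\cp_1$. The relations (\ref{ra}), (\ref{rb}), (\ref{rc}) for it follow from (\ref{rc}), (\ref{ra}), (\ref{rb}) for $\psi_2$ respectively, because
$$\ca_4\cp_2\ca_3\cp_1=\cp_2\ca_1,\qquad\ca_4\cp_3\ca_2\cp_1=1,\qquad\ca_4\cp_1=\cp_1\ca_2.$$
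Finally $\ca_1\psi_2\cp_1$ lies in $\End^{-2}(FE)$ or in $\End^{-2}(EF)$. These two spaces are isomorphic by adjunction, so both vanish.
\end{proof}

The relations are symmetric in $E$ and $F$. One can picture $\psi$ as a triple crossing in the sense of Thurston \cite{Th}. A \emph{diagram} is a formal homogeneous linear combination of composites of the symbols $x_i,\cp_i,\ca_i,\psi_i$, going from one word to another. A diagram can be evaluated in any triple. The \emph{bubbles} are the diagrams $\beta_a:=\ca_1x_1^a\cp_1$ on the empty words, for $a>0$.

\begin{lemma}\label{full}
Consider the triple in $\fU$.

(i) A monomial of length $m$ in $\sE$ and $\sF$, with source and target in $\{-1,1\}$, is a summand of a sum of shifts of words of length at most $m$.

(ii) Every homogeneous $2$-morphism between words is the value of a diagram.
\end{lemma}
\begin{proof}
By (U1), exchanging adjacent letters $\sE$ and $\sF$ changes a monomial only by adding or removing shorter monomials as summands. So (i) follows by induction on $m$.

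Write $w_m$ for the word of length $m$ with a given source. Units and counits identify $\Hom^\bullet(w_a,w_b)$ with $\End^\bullet(w_m)$, where $2m=a+b$. We prove (ii) by induction on $m$. The case $m=0$ is contained in (U1). Let $J\subset\End^\bullet(w_m)$ be the ideal of $2$-morphisms that factor through sums of shifts of shorter monomials. By (i) and induction, $J$ is spanned by diagrams.

Modulo shorter monomials, the mixed crossings $\sigma$ are invertible and commute with the dots. So by (U2), $\End^\bullet(w_m)/J$ is a quotient of $NH_a\otimes NH_b\otimes\End^\bullet(1_{\pm1})$, where $a$ and $b$ now count the two kinds of letters. This tensor product is the matrix algebra $\End_Z(P)$, where $P=k[x_1,\dots,x_m]\otimes\End^\bullet(1_{\pm1})$ and $Z=P^{S_a\times S_b}$. Hence $\End^\bullet(w_m)/J$ acts faithfully on a graded quotient of $P$. There $\psi_i$ kills $1$ for degree reasons, so by (\ref{ra})--(\ref{rc}) it acts as the divided difference in $x_i$ and $x_{i+2}$, up to sign. These operators, the dots and the bubbles generate $\End_Z(P)$.
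\end{proof}

\subsection{Diagrams on simple objects}
A \emph{representation} of a triple is an action of the full sub-$2$-category on $\cC,\cD$ by exact functors on two graded abelian categories, subject to two conditions.

(R1) The dots are nilpotent, and all sufficiently long products of bubbles are zero.

(R2) For each simple object $L$ there is an exact functor $\phi_L$ to graded vector spaces which commutes with shifts, has $\phi_L(L)=k$, and kills every object having no shift of $L$ as a subquotient.

\begin{ex}\label{grass}
The action in (U3) gives a representation of the triple in $\fU$. Up to shift, $\phi_L$ is the forgetful functor.
\end{ex}

\begin{ex}\label{functors}
Take a triple in $\fK$ and fix $\cZ\in\{\cC,\cD\}$. Regard $\fK(\cX,\cZ)$ as a graded category, using the morphisms $\Hom^{ev}$ of even degree. Let $\mathscr V(\cX)$ be the abelian category of graded linear functors from it to graded vector spaces. A $1$-morphism $G:\cX\to\cY$ gives an exact functor $\mathscr V(\cX)\to\mathscr V(\cY)$ by $(GL)(P):=L(PG)$.

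Condition (R1) holds because the spaces $\Hom^\bullet$ are finite dimensional. For the same reason, the simple objects are the shifts of the functors $\Hom^{ev}(P,-)/\mathrm{rad}$ with $P$ indecomposable, and evaluation at $P$ gives (R2). Suppose that a morphism $g$ of $\fK(\cX,\cZ)$ acts by zero on every simple $L\in\mathscr V(\cX)$. Evaluating at $1_\cZ$ gives $L(g)=0$ for all such $L$. So $g$ lies in the Jacobson radical of the category $\fK(\cX,\cZ)$.
\end{ex}

Fix a representation. We state everything for objects on the side of $\cC$; the same statements hold with $E$ and $F$ exchanged. Let $L$ be simple. The bubbles vanish on $L$, as they are nilpotent. Also $EL\neq0$, as $\ca_1\cp_1=1$. The \emph{level} of $L$ is the largest $N$ such that $x^N\neq0$ on $EL$.

Fix $L$ of level $N$. Call an object \emph{small} if it has a finite filtration such that, for each successive quotient $Q$, the bubbles vanish on $Q$ and $x^N=0$ on $EQ$. Small objects form a Serre subcategory, which contains no simple object of level $N$. For full $\slt$-actions, statements like the next lemma are in \cite[\S5]{CR}.

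\begin{lemma}\label{simple}
(i) The object $K:=x^NEL$ is simple of level $N$, and $y^NFK$ is a shift of $L$.

(ii) The functors $E$ and $F$ preserve small objects.

(iii) The kernel of $x^N:EL/xEL\to K$ is small.
\end{lemma}
\begin{proof}
Let $Q$ be an object on which the bubbles vanish, and suppose that $x^{d+1}=0$ on $EQ$. We claim that
\begin{align}\label{power}
x_2^d=\sum_{a+b=d}x_1^a\cp_1\ca_1x_1^b\qquad\text{on }FEQ.
\end{align}
Indeed, on $FEFEQ$ relation (\ref{rb}) gives
$$x_2^{d+1}\psi_2=\psi_2x_4^{d+1}+\sum_{a+b=d}x_2^a(\cp_2\ca_3-1)x_4^b.$$
Compose with $\ca_1$ on the left and $\cp_1$ on the right. The left side becomes zero, because $\ca_1x_2=\ca_1x_1$. The first term on the right becomes zero by (\ref{r0}). The term $x_2^a\cp_2\ca_3x_4^b$ becomes $x_1^a\cp_1\ca_1x_1^b$. The term $x_2^ax_4^b$ becomes $\beta_ax_2^b=0$ if $a>0$, and $x_2^d$ if $a=0$. This proves (\ref{power}).

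(i) On $FK\subset FEL$ we have $x_1=0$, so $x_2^N=x_1^N\cp_1\ca_1$ there. Let $0\neq K'\subset K$. The map $\ca_1:FK'\to L$ is adjoint to the inclusion $K'\to EL$, so it is nonzero and hence surjective. Since $FK'$ is stable under $x_2$, it contains the image of $x_1^N\cp_1:L\to FK$. This last map is adjoint to the surjection $x^N:EL\to K$. So the composite $EL\to K\to K/K'$ is zero, and $K'=K$. Moreover $x_2^NFK$ is the image of the nonzero map $x_1^N\cp_1$. It is therefore a shift of $L$, and it is killed by $x_2$.

(ii) If $N=0$ then small objects are zero. Otherwise let $Q$ be as in the definition. By (\ref{power}) with $d=N-1$ we have $x_2^N=\sum_{a+b=N-1}x_1^{a+1}\cp_1\ca_1x_1^b$ on $FEQ$. On $x_1^iFEQ$ only the terms with $a\geq i$ survive, so $x_2^N$ maps it into $x_1^{i+1}FEQ$. Thus $y^N=0$ on $F(x^iEQ/x^{i+1}EQ)$. By (R1) we can refine the filtration $x^iEQ$ until the bubbles vanish on its quotients.

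(iii) By (\ref{power}), $x_2^N$ agrees with $\cp_1\ca_1x_1^N$ modulo $x_1FEL$. So $y^N=0$ on $F$ of the kernel, and we refine as before.
\end{proof}

The following proposition replaces all the relations that we are unable to check.

\begin{prop}\label{key}
Whether a given diagram acts by zero on a simple object $L$ depends only on the level of $L$. It does not depend on the triple or on the representation.
\end{prop}
\begin{proof}
Let $N$ and $K$ be as above, and let $w_m$ be the word of length $m$ that can be applied to $L$. Put $V_m:=\phi(w_mL)$, where $\phi=\phi_L$ for even $m$ and $\phi=\phi_K$ for odd $m$. Both functors kill small objects.

By lemma \ref{simple}, modulo small objects $x^iEL$ is a composition series of $EL$. Its $N+1$ factors are shifts of $K$, and $x$ maps each factor isomorphically to the next. The same holds for $FK$, with factors $L$. By induction on $m$, modulo small objects $w_mL$ has length $(N+1)^m$, and all its factors are shifts of $L$ or of $K$, according to the parity of $m$. The same induction shows that $V_m$ has a basis
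$$x_1^{a_1}\cdots x_m^{a_m}v_m,\qquad0\leq a_i\leq N,$$
for a homogeneous vector $v_m$.

\medskip
\textit{Claim 1:} A diagram $w_m\to w_l$ acts by zero on $L$ if and only if the induced map $V_m\to V_l$ is zero.

\textit{Proof of claim 1:} Suppose that the induced map is zero, and let $Q\subset w_lL$ be the image of the diagram. Then $\phi(Q)=0$, so $Q$ is small. The left adjoint $w_l^*$ is again a word, so $w_l^*Q$ is small too. Since $L$ is simple and not small, $\Hom^\bullet(Q,w_lL)=\Hom^\bullet(w_l^*Q,L)=0$. Hence $Q=0$. The converse is clear.

\medskip
The map $\ca_1x_1^N:FEL\to L$ is adjoint to $x^N$, so it is surjective. Hence $\ca_1x_1^N:V_m\to V_{m-2}$ is surjective. It kills $x_1V_m+x_2V_m$ and commutes with the remaining dots, so it sends $v_m$ to a generator. We rescale inductively so that $\ca_1x_1^Nv_m=v_{m-2}$. For degree reasons,
\begin{align}\label{degrees}
\psi_iv_m=0,\qquad\ca_ix_i^rv_m=0\quad\text{for }r<N.
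\end{align}
Define monic polynomials $A_i,B_i\in k[x_1,\dots,x_{i-1}][u]$, of degrees $N+1$ and $N$, by
$$A_1=u^{N+1},\quad B_1=u^N,\quad A_{i+1}=(u-x_i)B_i(u),\quad B_{i+1}=\frac{A_i(u)-A_i(x_i)}{u-x_i}.$$

\textit{Claim 2:} Whenever the expressions are defined, we have
$$(a_i)\ \ A_i(x_i)v_m=0,\qquad(b_i)\ \ \ca_ix_i^Nv_m=v_{m-2},\qquad(c_i)\ \ \cp_iv_{m-2}=B_i(x_{i+1})v_m.$$

\textit{Proof of claim 2:} We know $(a_1)$ and $(b_1)$, and $(c_1)$ follows from (\ref{power}) and (\ref{degrees}). Assume the three statements for $i$. Multiplying $(c_i)$ by $x_{i+1}-x_i$ gives $(a_{i+1})$. Applying $\ca_{i+1}$ to $(c_i)$ and using (\ref{degrees}) gives $(b_{i+1})$. Relation (\ref{ra}) gives
$$\psi_ix_i^r=x_{i+2}^r\psi_i-\sum_{a+b=r-1}x_{i+2}^a(1-\cp_{i+1}\ca_i)x_i^b.$$
Applying $\psi_i$ to $(a_i)$ and using (\ref{degrees}) and $(b_i)$, we obtain $0=-B_{i+1}(x_{i+2})v_m+\cp_{i+1}v_{m-2}$. This is $(c_{i+1})$.

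\medskip
Counting dimensions, we conclude that
$$V_m\cong k[x_1,\dots,x_m]/(A_1(x_1),\dots,A_m(x_m)),\qquad v_m\leftrightarrow1.$$
Each of $\cp_i,\ca_i,\psi_i$ commutes with the dots on the letters that it does not involve. So $\cp_i$ is determined by $(c_i)$. Since $\ca_ix_{i+1}=\ca_ix_i$, the map $\ca_i$ is determined by the vectors $\ca_ix_i^rv_m$, and hence by (\ref{degrees}), $(b_i)$ and $(a_i)$. Then $\psi_i$ is determined by $\psi_iv_m=0$ and (\ref{ra})--(\ref{rc}). Thus the action of every diagram on the spaces $V_m$ depends only on $N$. Claim 1 finishes the proof.
\end{proof}

\subsection{Lifting the Rickard complex}
\begin{theorem}\label{abstract}
For every triple $\cB\to\cC\to\cD$ of smooth and proper dg categories there is an equivalence $T:\cC\to\cD$. It is an iterated cone of shifts of summands of the functors $(EF)^jE$.
\end{theorem}
\begin{proof}
Choose $N_0$ such that $x^{N_0+1}=0$ in $\End^\bullet(E)$. Let $\bar\fU$ be the quotient of $\fU$ in which all weights $\lambda$ with $|\lambda|>2N_0+1$ are set to zero. Consider the $2$-category with two objects whose $1$-morphisms are the words, and whose $2$-morphisms are the diagrams modulo those that vanish both in $\fK$ and in $\bar\fU$. Adjoin even shifts, finite sums and summands, and call the result $\fS$. There are $2$-functors
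$$\fK\xleftarrow{\ r\ }\fS\xrightarrow{\ \pi\ }\bar\fU.$$
Every $1$-morphism $X$ of $\fS$ has a left adjoint $X^*$. By lemma \ref{full}, $\pi$ is surjective on $2$-morphisms. Let $J$ be its kernel. By construction $r$ is injective on $J$.

\medskip
\textit{Step 1: $J(X,X)$ is a nilpotent ideal for every $X$.} For $N\leq N_0$ the action (U3) factors through $\bar\fU$, and its simple objects in weights $\pm1$ have level $N$. The simple objects in example \ref{functors} have level at most $N_0$. By proposition \ref{key}, a diagram that vanishes in $\bar\fU$ acts by zero on all of them. So $r$ embeds $J(X,X)$ in the radical of the finite dimensional algebra $\End^{ev}(rX)$.

It follows that idempotents lift along $\pi$. It also follows that a $2$-morphism of $\fS$ is a split epimorphism, or a split monomorphism, as soon as its image is. By cancelling split differentials, starting from the ends of a bounded complex $C$ over $\fS$, we obtain two statements.

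(a) If $\pi C$ is homotopy equivalent to a complex in homological degrees $\geq j$, then so is $C$.

(b) If $\pi C$ is homotopy equivalent to an identity $1$-morphism, then so is $C$.

\medskip
\textit{Step 2: the Rickard complex lifts to $\fS$.} Let $\Theta=(X_\bullet,d)$ be the image of $\Theta_{-1}$ in $\bar\fU$. It is bounded and invertible. By lemma \ref{full}, each term of $\Theta_{-1}$ is a shifted summand of a word. All the shifts are even, since the differentials are nonzero and diagrams have even degree. So $X_j$ lifts to a $1$-morphism $\tilde X_j$ of $\fS$.

The adjoint $X_j^*$ is a shifted summand of $\sE^j\sF^{j+1}1_1$. By (U4), the complex $\Theta\sE^j$ is homotopy equivalent to one in degrees $\geq j$. Hence the same holds for $\Theta X_j^*$.

Suppose that $d_1,\dots,d_j$ have been lifted so as to form a complex $\tilde\Theta_{\leq j}$. By (a), the complex $\tilde\Theta_{\leq j}\tilde X_{j+1}^*$ is split exact in degrees $<j$. It remains so after applying any additive functor. By adjunction, the complexes
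\begin{align}\label{exact}
J(\tilde X_{j+1},\tilde\Theta_{\leq j})\quad\text{and}\quad\Hom^\bullet_{\fK}(r\tilde X_{j+1},r\tilde\Theta_{\leq j})
\end{align}
are therefore exact in degrees $<j$. Let $g$ be any lift of $d_{j+1}$. Then $\tilde d_jg$ is a cycle of degree $j-1$ in the first complex, so $\tilde d_jg=\tilde d_jg'$ for some $g'\in J$. Put $\tilde d_{j+1}:=g-g'$. Continuing in this way gives a bounded complex $\tilde\Theta$ which lifts $\Theta$. By (b), both $\tilde\Theta^*\tilde\Theta$ and $\tilde\Theta\tilde\Theta^*$ are homotopy equivalent to identities.

\medskip
\textit{Step 3: the complex $Y_\bullet:=r\tilde\Theta$ has a convolution.} We construct twisted complexes of bimodules $T_j$, with terms $Y_i[i]$ for $i\leq j$, whose components between consecutive terms represent the differentials of $Y_\bullet$. Put $T_0:=Y_0$. Given $T_j$, its filtration yields a spectral sequence converging to $\Hom^\bullet(Y_{j+1},T_j)$. The first page is the second complex in (\ref{exact}). So the second page is concentrated in column $j$, and the cycle $Y_{j+1}\to Y_j$ lifts to a map $Y_{j+1}[j]\to T_j$. Let $T_{j+1}$ be its cone. We put $T:=T_j$ for large $j$.

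\medskip
\textit{Step 4: $T$ is invertible.} Taking adjoints and tensor products of twisted complexes shows that $T^*T$ is a convolution of $r(\tilde\Theta^*\tilde\Theta)$. So for $P\in\fK(\cC,\cC)$ there is a finite spectral sequence, natural in $P$, which has first page $\Hom^\bullet(P,r(\tilde\Theta^*\tilde\Theta))$ and converges to $\Hom^\bullet(P,T^*T)$. By step 2 its second page is $\Hom^\bullet(P,1_\cC)$, placed in column zero. The Yoneda lemma gives $T^*T\cong1_\cC$. In the same way $TT^*\cong1_\cD$.
\end{proof}

\section{Main theorem}\label{mainsection}
Let $\cA$ be connected $2$-Calabi--Yau. Let $(M,\alpha,\UU)$ be a smooth projective moduli space of dimension $2n\geq4$ with $H^1(M,\OO_M)=0$. We keep the notation of lemma \ref{local}. The diagonal is smooth of codimension $2n$, so we have the following depth estimate for local cohomology.

\medskip
(D) If $C$ is locally a bounded complex of finite free modules in degrees $\geq-m$, then the complex of sheaves $R\underline\Gamma_\Delta(C)$ has cohomology only in degrees $\geq2n-m$.

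\medskip
Since $\chi(U_p,U_p)=2-2n\neq0$, lemma \ref{cylemma} gives a class $h\in HH^2(\cA)$ which is nonzero on some $U_p$. It defines a section of $\cH^2(H|_\Delta)=\OO_M$, so it is nonzero on every $U_p$. The crossing $\tau$ will be an endomorphism of the object
$$G:=R\Gamma(M,\LL\otimes\UU^{\boxtimes(2n-2)})\in\Sym^{2n-2}(\cA).$$
The algebra $H^\bullet(M,\OO_M)$ acts on $G$. So does $h^{(2n-2)}$, which is central in $\End^\bullet(G)$.

\begin{lemma}\label{crossing}
After multiplying $h$ by a scalar, there are $\tau\in\End^{-2}(G)$ and $s\in H^2(M,\OO_M)$ such that
$$\tau^2=0,\qquad s\tau+\tau s-h^{(2n-2)}\tau=1.$$
Under (\ref{duality}), $\tau$ corresponds to a map $\NN\to(\Sym^{2n-2}H)[2n-2]$ which is an isomorphism away from $\Delta$.
\end{lemma}
\begin{proof}
In this proof we write $h$ for $h^{(2n-2)}$. Put $C:=\NN^{-1}\otimes(\Sym^{2n-2}H)[2n]$, so that $\End^\bullet(G)=H^\bullet(M\times M,C)$ by (\ref{duality}). Let $j$ be the inclusion of the complement of $\Delta$. Since $\NN=\det W$ there, we have a triangle
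$$R\underline\Gamma_\Delta(C)\to C\to Rj_*\OO[2].$$
The first term lies in degrees $\geq0$ by (D). Also $j_*\OO=\OO$ and $R^1j_*\OO=R^2j_*\OO=0$, since $2n\geq4$. Hence
$$\cH^{<-2}(C)=0,\quad\cH^{-2}(C)=\OO,\quad\cH^{-1}(C)=0,\quad\cH^0(C)=\cH^0(R\underline\Gamma_\Delta(C)).$$
Locally, the first differential of $\Sym^{2n-2}H$ is a nonzero scalar multiple of $a:R\to V$. So the last sheaf is locally the annihilator of $I$ in $H^{2n}_I(R)$, which is isomorphic to $R/I$. Thus $\cH^0(C)$ is a line bundle on $\Delta$.

It follows that $\End^{<-2}(G)=0$, and that $\End^{-2}(G)$ is spanned by the element $\tau$ corresponding to $1\in H^0(\OO)$. In particular $\tau^2=0$, and the last assertion of the lemma holds. We also get an exact sequence
$$0\to H^2(M\times M,\OO)\to\End^0(G)\to H^0(\Delta,\cH^0(C)).$$
As $H^1(M,\OO_M)=0$, the first term is the sum of two copies of $H^2(M,\OO_M)$. The first map is $(s_1,s_2)\mapsto s_1\tau+\tau s_2$.

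Locally, $h$ acts on $\Sym^{2n-2}H$ as the derivation that sends $e$ to $uf$ and kills $V$ and $f$, where $u\in R$ is a unit. It sends the cocycle $c^{n-1}$, of degree $2n-2$, to $(n-1)uc^{n-2}f^2$. This is nonzero modulo $\mathfrak m$, whereas the differential vanishes modulo $\mathfrak m$. So its class generates $\cH^0(C)$. Hence $h:\cH^{-2}(C)\to\cH^0(C)$ is surjective. The image of $h\tau$ is thus a nowhere vanishing section of $\cH^0(C)$, and it spans the global sections. After multiplying $h$ by a scalar we can therefore write
\begin{align}\label{one}
1=s_1\tau+\tau s_2-h\tau.
\end{align}

It remains to show that $z:=s_1-s_2$ is zero. Multiplying (\ref{one}) by $\tau$ on either side gives $\tau s_1\tau=\tau=\tau s_2\tau$, so $\tau z\tau=0$. Multiplying (\ref{one}) by $\tau z$ on the left gives $\tau z=\tau zs_1\tau$. Multiplying it by $z\tau$ on the right gives $z\tau=\tau s_2z\tau$. Hence
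$$\tau z-z\tau=\tau z\cdot z\tau=\tau z\tau\cdot s_2z\tau=0.$$
The first map in the exact sequence is injective, so $z=0$.
\end{proof}

Now put
$$\cB:=\Sym^{n-2}(\cA)^{op},\qquad\cC:=D^b(M,\alpha^{-n}),\qquad\cD:=\Sym^n(\cA),$$
and define $E':\cB\to\cC$ and $E:\cC\to\cD$ by the kernels
$$E':=\LL\otimes\UU^{\boxtimes(n-2)}\in\cB^{op}\otimes\cC,\qquad E:=\UU^{\boxtimes n}\in\cC^{op}\otimes\cD.$$
The kernel of $EE'$ is the restriction of $G$ from $S_{2n-2}$ to $S_{n-2}\times S_n$. So $\tau$ acts on $EE'$. We set
$$x:=s-h^{(n)}\in\End^2(E),\qquad x':=h^{(n-2)}-s\in\End^2(E').$$

\begin{prop}\label{geometrictriple}
These data form a triple in $\fK$.
\end{prop}
\begin{proof}
(T1) The actions of $s$ on $E$ and on $E'$ induce the same endomorphism of $EE'$. The classes $h^{(n)}$ and $h^{(n-2)}$ are central in $\End^\bullet(EE')$, and their sum is $h^{(2n-2)}$. So both $x\tau-\tau x'$ and $\tau x-x'\tau$ are equal to $s\tau+\tau s-h^{(2n-2)}\tau=1$.

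\medskip
(T2) The kernel of $FE$ is $(\Sym^nH)[2n]$. For a kernel $P\in\fK(\cC,\cC)$ we have natural isomorphisms
$$\Hom^\bullet(E'F',P)\cong\Hom^\bullet(E',PE')\cong H^\bullet(M\times M,P\otimes\NN^{-1}\otimes\Sym^{n-2}H).$$
We use them, and the Yoneda lemma, to identify $E'F'$ with $\NN\otimes(\Sym^{n-2}H)^\vee$. Take $P=FE$. The middle term is then $\End^\bullet(EE')$, the element $\sigma$ corresponds to $\tau$, and the second isomorphism is (\ref{duality}). So $\sigma$ is contraction with the composite
$$\NN\xrightarrow{\ \tau\ }(\Sym^{2n-2}H)[2n-2]\to(\Sym^nH\otimes\Sym^{n-2}H)[2n-2].$$
Away from $\Delta$ this composite is the comultiplication $\det W\to\Lambda^nW\otimes\Lambda^{n-2}W$, up to a nonzero scalar. The comultiplication is nondegenerate, so $\sigma$ is an isomorphism there.

Let $Q$ be the cone of $\sigma:E'F'[2]\to FE$. It is supported on $\Delta$. Locally, $FE$ is a complex of free modules in degrees $[-2n,0]$, and $E'F'[2]$ is one in degrees $[2-2n,-2]$. So $Q$ is a complex of free modules in degrees $[-2n,0]$. By (D), $Q=R\underline\Gamma_\Delta(Q)$ has cohomology only in degree $0$. That cohomology is the cokernel of $b:Vf^{n-1}\to Rf^n$, which is $R/I$. Thus $Q$ is a line bundle on $\Delta$.

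We must show that the composite $\OO_\Delta\xrightarrow{\eta}FE\to Q$ is an isomorphism. It is a map of line bundles on $\Delta$. So it suffices to show that it is nonzero on $H^{-2n}$ of the derived fibre at each point $(p,p)$. There $\eta$ induces the map $\Hom(\OO_p,\OO_p)\to\Hom(E\OO_p,E\OO_p)$, which is nonzero. The map induced by $FE\to Q$ is injective, because $E'F'[2]$ has no term in degree $-2n$.

\medskip
(T3) Both $\cC$ and $\cD$ are $2n$-Calabi--Yau, so the two adjoints of $E$ agree. Lemma \ref{cylemma} gives $\End^0(1_\cD)=k$. Lemma \ref{local}(iii) gives $\End^0(E)=H^0(M,\Sym^n(H|_\Delta))=k$. Finally, the complex $\cHom(\Sym^nH,\Sym^nH)$ is a vector bundle in degree $0$ away from $\Delta$, and locally it has terms in degrees $\geq-2n$. By (D) it has no cohomology sheaves in negative degrees. So $\End^{<0}(FE)=0$.
\end{proof}

\begin{theorem}\label{main}
Let $\cA$ be a connected $2$-Calabi--Yau category. Let $(M,\alpha,\UU)$ be a smooth projective moduli space of objects of $\cA$, of dimension $2n\geq4$ and with $H^1(M,\OO_M)=0$. Then there is an equivalence of dg categories
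$$D^b(M,\alpha^{-n})\simeq\Sym^n(\cA).$$
\end{theorem}
\begin{proof}
Apply theorem \ref{abstract} to the triple of proposition \ref{geometrictriple}.
\end{proof}

\begin{cor}
In the situation of theorem \ref{main}, the category $D^b(M,\alpha^{-n})$ depends only on $\cA$ and $n$. Moreover $\bigoplus_{p-q=i}H^q(M,\Omega^p_M)$ is isomorphic to the degree $i$ part of the coefficient of $t^n$ on the right side of (\ref{fock}).
\end{cor}
\begin{proof}
The first statement is immediate. In characteristic zero a Brauer twist does not change Hochschild homology \cite{TV}. So the second follows from (\ref{fock}) and the Hochschild--Kostant--Rosenberg theorem.
\end{proof}

\begin{rmk}
The hypothesis $H^1(M,\OO_M)=0$ cannot be dropped. For an abelian surface $A$, the fourfold $A\times\hat A$ is a moduli space of objects of $D^b(A)$: it parametrizes ideal sheaves of points tensored with line bundles in $\mathrm{Pic}^0(A)$. Its Hochschild homology has dimension $256$. By (\ref{fock}), that of $\Sym^2(D^b(A))$ has dimension $144$.
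\end{rmk}

\begin{cor}\label{examples}
Let $k=\mathbb C$. Let $\cA$ be the derived category of a twisted projective K3 surface, or the Kuznetsov component of a smooth cubic or Gushel--Mukai fourfold. Let $v$ be a primitive algebraic Mukai vector with $v^2=2n-2\geq2$. Let $M(v)$ be the moduli space for a $v$-generic stability condition in the distinguished component, and let $\alpha$ be the Brauer class of its universal family. Then
$$D^b(M(v),\alpha^{-n})\simeq\Sym^n(\cA).$$
In particular:

(i) For every smooth cubic fourfold not containing a plane, the Lehn--Lehn--Sorger--van Straten eightfold $Z$ satisfies $D^b(Z,\alpha^{-1})\simeq\Sym^4(\cA)$, where $\alpha^3=1$.

(ii) For a Gushel--Mukai fourfold, let $v_1,v_2$ be the two standard orthogonal classes of square $2$. Let $v=av_1+bv_2$ with $a,b$ coprime, so that $n=a^2+b^2+1$. Then $\Sym^n(\cA)$ is equivalent to $D^b(M(v))$ if $n$ is even, and to $D^b(M(v),\alpha)$ if $n$ is odd.
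\end{cor}
\begin{proof}
By \cite{BM,BLMNPS,PPZ}, the space $M(v)$ is a projective hyperkähler manifold of dimension $2n$. It parametrizes stable objects of one phase, and the moduli stack is a $\mathbb G_m$-gerbe over it. Stability gives condition (i) of definition \ref{moduli}, and openness of stability gives condition (ii). So theorem \ref{main} applies.

For $P\in\cA$, the determinant of $\cHom(P,\UU)$ is a line bundle twisted by $\alpha^{\chi(P,U_p)}$. So the order of $\alpha$ divides the pairing of $v$ with the class of any object. By \cite{LPZ} we have $Z\cong M(2\lambda_1+\lambda_2)$, where $\lambda_1,\lambda_2$ is the standard basis of the $A_2$-lattice in the Mukai lattice. Here $(2\lambda_1+\lambda_2,\lambda_1)=3$, which gives (i). In (ii) the pairings of $v$ with $v_1,v_2$ are $2a,2b$, so $\alpha^2=1$.
\end{proof}

The case $(a,b)=(1,2)$ of (ii) is the one left open in \cite{LB}. For odd $n$ and a very general fourfold, \cite[Theorem 1.4]{LB} shows that the twist in (ii) is necessary.

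\end{document}
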